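\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}{Example}

\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{center}
{\Large \bf Cluster structures and traces in the cluster category of an algebra of global dimension two}

\bigskip

Claude. Autonomous unpublished manuscript
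\end{center}

\begin{abstract}
Let $A$ be a finite dimensional algebra of global dimension at most two over an algebraically closed field, and suppose that Amiot's generalized cluster category $\C_A$ is Hom-finite. We prove that no cluster tilting object of $\C_A$, reachable or not, has a loop or a $2$-cycle in its quiver. Hence $\C_A$ always has a cluster structure. The reason is that the endomorphism algebra of every cluster tilting object carries a grading for which the radical, taken modulo commutators, lies in positive degrees. As an application, $\C_A$ is the cluster category of an acyclic quiver $Q$ if and only if the extended quiver of $A$ is mutation equivalent to $Q$. We also show that Keller's potential of $A$ is non-degenerate, and that so is every reduced Jacobi-finite potential with an acyclic cut.
\end{abstract}

\textbf{Key words.} Generalized cluster category; Cluster tilting object; Cluster structure; Hattori--Stallings trace; Non-degenerate potential.
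\medskip

\textbf{Mathematics Subject Classification.} 16G20; 13F60; 16E35; 18G80

\section{Introduction}

Cluster structures, in the sense of Buan--Iyama--Reiten--Scott \cite{BIRS}, express that a triangulated category follows the combinatorics of a cluster algebra. Let $\C$ be a Hom-finite $2$-Calabi--Yau triangulated category with cluster tilting objects. For a basic cluster tilting object $T=T_1\oplus\cdots\oplus T_n$, write $Q_T$ for the Gabriel quiver of $\End_{\C}(T)$. By Iyama--Yoshino \cite{IY}, each $T_j$ can be exchanged in exactly one way to give another cluster tilting object $\mu_jT$. The category $\C$ has a cluster structure when the following hold for every $T$:
\begin{enumerate}
\item $Q_T$ has neither loops nor $2$-cycles;
\item $Q_{\mu_jT}$ is the Fomin--Zelevinsky mutation of $Q_T$ at $j$, for every $j$.
\end{enumerate}
If the first condition holds for all $T$, then so does the second \cite[Theorem II.1.6]{BIRS}. These are the conditions under which Palu's cluster character \cite{Pal} produces the cluster variables of $Q_T$. The first one is a real restriction. It fails, for instance, for many hypersurface singularities \cite{BIKR}.

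A basic source of $2$-Calabi--Yau categories is the construction of Amiot \cite{Ami}. An algebra $A$ of global dimension at most two is called $\tau_2$-finite if some tensor power of the bimodule $\Ext^2_A(DA,A)$ vanishes. To such an algebra Amiot attaches a Hom-finite $2$-Calabi--Yau category $\C_A$ in which $A$ becomes a cluster tilting object. For hereditary $A$ it is the cluster category of \cite{BMRRT}. Keller \cite{Kel} describes $\C_A$ by a quiver with potential $(\widetilde Q_A,W_A)$, where the extended quiver $\widetilde Q_A$ has one new arrow for each minimal relation of $A$. The construction leaves a basic question unanswered: does $\C_A$ always have a cluster structure? The absence of loops and $2$-cycles enters as a hypothesis in the theory of graded mutation of Amiot--Oppermann \cite{AO14}.

A positive answer is known for several families. Buan--Marsh--Reiten \cite{BMR} treat hereditary algebras, and Barot--Kussin--Lenzing \cite{BKL} treat canonical algebras. Geiss--Leclerc--Schr\"oer \cite{GLS} and Buan--Iyama--Reiten--Scott \cite{BIRS} treat categories coming from preprojective algebras, which have the form $\C_A$ by \cite{Ami,ART}. On the side of potentials, Derksen--Weyman--Zelevinsky \cite{DWZ} show that mutation never creates $2$-cycles if the potential is rigid, or if it is sufficiently generic over an uncountable field. See \cite{CT,HZ} for recent work on Jacobi-finiteness and rigidity. The potential $W_A$ is prescribed by the relations of $A$, and it need not be rigid. The closest work to ours is that of de Thanhoffer de V\"olcsey and Van den Bergh \cite{TV}. They prove non-degeneracy for certain graded $3$-Calabi--Yau Jacobian algebras, coming from McKay quivers and del Pezzo surfaces, by comparing the degrees occurring in the zeroth Hochschild homology with the degree of the potential. Results on non-degeneracy concern only what can be reached by mutation, and a Jacobi-finite potential may have unreachable cluster tilting objects \cite{Pla}.

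We answer the question affirmatively for every $\tau_2$-finite algebra of global dimension at most two, over an algebraically closed field of any characteristic. The quiver of $A$ may have oriented cycles, and the cluster tilting objects need not be reachable. The comparison of degrees that we use is the idea of \cite{TV}. Our main task is to obtain the required information on degrees at an arbitrary cluster tilting object $T$, without any sequence of mutations. We present $A$ by $T$, and we write the trace of an endomorphism of $T$ as a difference of two traces coming from $A$. These are controlled by a theorem of Lenzing \cite{Len}, whose relevance to loops and $2$-cycles of cluster tilting objects goes back to \cite{GLS}.

The sections are arranged as follows. Section 2 collects facts on presentations, traces and generalized cluster categories. In Section 3 we give a criterion for a graded algebra to have no loops and no $2$-cycles, with examples showing that its hypotheses are needed. In Section 4 we verify the criterion for all cluster tilting objects in a suitable graded setting (Theorem \ref{graded}). Section 5 contains the main result (Theorem \ref{main}) and its applications to algebras of acyclic cluster type and to quotient singularities. In the last section we prove the non-degeneracy of $W_A$ and of other potentials with a cut (Theorem \ref{qp}).

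\section{Preliminaries}

We fix an algebraically closed field $k$ and write $D=\Hom_k(-,k)$. Triangulated categories are $k$-linear, Hom-finite and Krull--Schmidt. Such a category is called algebraic if it is equivalent to the stable category of a Frobenius category. Finite dimensional algebras are basic, modules are right modules, and gradings are by $\Z$. An arrow $b$ of a quiver goes from $s(b)$ to $t(b)$. Paths are composed from right to left, like morphisms.

\begin{defn}
A functorially finite subcategory $\T$ of a triangulated category $\D$ is cluster tilting if
$$\T=\{X\mid \Hom(\T,X[1])=0\}=\{X\mid \Hom(X,\T[1])=0\}.$$
An object $T$ is cluster tilting if $\add T$ is so. An object $X$ is rigid if $\Hom(X,X[1])=0$.
\end{defn}

Let $\T$ be cluster tilting. By \cite[Theorem 3.1]{IY}, every $X\in\D$ lies in a triangle
$$T^1\xrightarrow{\ d\ } T^0\xrightarrow{\ p\ } X\longrightarrow T^1[1],\qquad T^0,T^1\in\T .$$
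The complex $P_X=(T^1\xrightarrow{d}T^0)$, placed in degrees $-1$ and $0$, is called a presentation of $X$. We regard it as an object of the homotopy category $K^b(\T)$. The next lemma is standard; compare \cite{DK}.

\begin{lem}\label{pres}
Let $X,Y\in\D$.
\begin{itemize}
\item[$1.$] Any two presentations of $X$ are isomorphic in $K^b(\T)$.
\item[$2.$] If $\Hom(X,Y[1])=0$, then $\Hom_{K^b(\T)}(P_X,P_Y[1])=0$.
\end{itemize}
\end{lem}

\begin{proof}
1. Since $\Hom(\T,T^1[1])=0$, the map $p$ is a right $\T$-approximation. So $P_X$ is the direct sum of the presentation given by the minimal approximation and a contractible complex.

2. Let $u:T^1_X\to T^0_Y$. The composition of $p_Yu$ with $X[-1]\to T^1_X$ is zero, so $p_Yu=vd_X$ for some $v:T^0_X\to Y$. Write $v=p_Yv'$. Then $u-v'd_X$ factors through $d_Y$, that is, $u$ is null-homotopic.
\end{proof}

We shall need the Auslander--Reiten $4$-angles of Iyama--Yoshino.

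\begin{lem}[{\cite[Theorem 3.10]{IY}}]\label{AR}
Suppose that $\D$ has a Serre functor $\nu$, and put $F=\nu^{-1}[2]$. For every indecomposable $X\in\T$ there are triangles
$$Y\to E\xrightarrow{f} X\to Y[1],\qquad F^{-1}X\xrightarrow{g} E'\to Y\to F^{-1}X[1],$$
where $f$ is a sink map in $\T$ and $g$ is a source map in $\T$.
\end{lem}

For an algebra $\Lambda$, let $[\Lambda,\Lambda]$ be the linear span of the commutators. An endomorphism of a finitely generated projective $\Lambda$-module has a Hattori--Stallings trace in $\Lambda/[\Lambda,\Lambda]$, the class of the sum of its diagonal entries. For an endomorphism $y$ of a bounded complex of such modules, $\tr(y)$ denotes the alternating sum of the traces of its components. This trace is linear, vanishes on null-homotopic maps, and satisfies $\tr(yz)=\tr(zy)$. In particular it is invariant under homotopy equivalences.

\begin{lem}[\cite{Len}]\label{lenzing}
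If $B$ is a finite dimensional algebra of finite global dimension, then $\rad B\subset[B,B]$.
\end{lem}

Now let $A$ be a $\tau_2$-finite algebra of global dimension at most two. Let $\nu=-\otimes^{L}_ADA$ be the Serre functor of $D^b(A)=D^b(\mathrm{mod}\,A)$, and let $F=\nu^{-1}[2]$. The category $\C_A$ is the triangulated hull of the orbit category $D^b(A)/F$. It is algebraic, and it comes with a triangle functor $\pi:D^b(A)\to\C_A$ such that $\pi F\cong\pi$ and
\begin{equation}\label{orbit}
\Hom_{\C_A}(\pi X,\pi Y)=\bigoplus_{i\in\Z}\Hom_{D^b(A)}(X,F^iY).
\end{equation}
The quiver $\widetilde Q_A$ is obtained from the quiver of $A$ by adding an arrow $\rho_r:j\to i$ for each member $r$, going from $i$ to $j$, of a minimal system of relations. Keller's potential is $W_A=\sum_r\rho_r r$.

\begin{thm}[\cite{Ami,Kel}]\label{amiot}
The category $\C_A$ is Hom-finite and $2$-Calabi--Yau, and $\pi A$ is a cluster tilting object. The algebra $\End_{\C_A}(\pi A)$ is the Jacobian algebra of $(\widetilde Q_A,W_A)$, and $Q_{\pi A}=\widetilde Q_A$.
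\end{thm}

\section{Loops and $2$-cycles of graded algebras}

This section deals only with algebras. We isolate two properties of a grading which together exclude loops and $2$-cycles. For a finite quiver $Q$ we denote by $\widehat{kQ}$ the complete path algebra and by $\m$ the ideal generated by the arrows.

\begin{defn}\label{dual}
A finite dimensional graded algebra $\Lambda$ has dual relations if there are a finite quiver $Q$ with graded arrows and an isomorphism of graded algebras
$$\Lambda\cong \widehat{kQ}\big/\,\overline{(r_b\mid b\in Q_1)},$$
where the bar denotes closure, and $r_b\in\m^2$ is a possibly infinite linear combination of paths from $t(b)$ to $s(b)$ of degree $1-\deg b$.
\end{defn}

Here $r_b$ may be zero, and the degrees of the arrows may be any integers. Since $r_b\in\m^2$, the quiver $Q$ is the Gabriel quiver of $\Lambda$.

\begin{defn}\label{positive}
A finite dimensional graded algebra $\Lambda$ has positive traces if every homogeneous element of $\rad\Lambda$ of degree at most $0$ belongs to $[\Lambda,\Lambda]$.
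\end{defn}

The following proposition adapts the degree argument of \cite{TV} to finite dimensional algebras.

\begin{prop}\label{short}
If $\Lambda$ has dual relations and positive traces, then its Gabriel quiver has no loops and no $2$-cycles.
\end{prop}

\begin{proof}
For a set $\Omega$ of vertices, let $Q_\Omega$ be the full subquiver on $\Omega$. Let $\bar r_b$ be obtained from $r_b$ by deleting the paths that leave $\Omega$. Dividing $\Lambda$ by the ideal generated by the other vertices gives the finite dimensional algebra
$$\Lambda_\Omega=\widehat{kQ_\Omega}\big/\,\overline{(\bar r_b\mid b\text{ an arrow of }Q_\Omega)}.$$
Hence, if $Q_\Omega$ contains an oriented cycle, then some $\bar r_b$ is nonzero.

Assume that there is a loop at a vertex $j$, and take $\Omega=\{j\}$. We have
$$[\Lambda,\Lambda]\subset \rad^2\Lambda+\sum_{u\neq v}e_u\Lambda e_v ,$$
so no loop lies in $[\Lambda,\Lambda]$. Thus all loops have degree at least $1$, and all paths of length at least $2$ in $Q_\Omega$ have degree at least $2$. But for a loop $b$ the element $\bar r_b$ has degree $1-\deg b\leq0$. So every $\bar r_b$ is zero, a contradiction.

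Assume now that there is a $2$-cycle through vertices $i\neq j$, and take $\Omega=\{i,j\}$. As there are no loops, a path between $i$ and $j$ in $Q_\Omega$ has odd length. Therefore $\bar r_b\in\m^3$ for all $b$, and $\widehat{kQ_\Omega}/\m^3$ is a quotient of $\Lambda$. Let $a:i\to j$ and $c:j\to i$ be arrows. On this quotient, the sum of the coefficients of $ac$ and $ca$ is a linear form which vanishes on commutators and takes the value $1$ at $ac$. So $ac\notin[\Lambda,\Lambda]$, whence
$$\deg a+\deg c\geq1 .$$
It follows that a cycle of length $2l$ in $Q_\Omega$ has degree at least $l$. On the other hand $b\,\bar r_b$ is a combination of cycles of length at least $4$ and of degree $1$. So again every $\bar r_b$ is zero, a contradiction.
\end{proof}

The following examples show that neither the positivity nor the number $1$ in Definition \ref{dual} can be dispensed with.

\begin{exm}\label{abac}
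Let $Q$ have arrows $a:1\to2$ and $b,c:2\to1$, with $\deg a=\deg b=0$ and $\deg c=1$. The cyclic derivatives of the potential $abac$ are
$$r_a=bac+cab,\qquad r_b=aca,\qquad r_c=aba.$$
Every path of length $4$ contains $aba$ or $aca$. So the Jacobian algebra is finite dimensional and has dual relations, although $Q$ has $2$-cycles. Here $ab$ has degree $0$ and is not a sum of commutators.
\end{exm}

\begin{exm}
Let $Q$ have arrows $a:1\to2$ of degree $0$ and $b:2\to1$ of degree $1$. The algebra $kQ/(bab,aba)$ has positive traces. Its relations $r_a=bab$ and $r_b=aba$ have degrees $2-\deg a$ and $2-\deg b$.
\end{exm}

\section{Traces of cluster tilting objects}

In this section $\D$ is an algebraic triangulated category with Serre functor $\nu$, and $F=\nu^{-1}[2]$. After replacing $\D$ by an equivalent category, we treat $F$ as an automorphism. We suppose that for all $X,Y\in\D$,
\begin{equation}\label{finite}
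\Hom(X,F^iY)=0\quad\text{for all but finitely many } i\in\Z .
\end{equation}

\begin{defn}
An object $T=T_1\oplus\cdots\oplus T_n$ of $\D$ is $F$-cluster tilting if the $T_j$ are indecomposable objects lying in different $F$-orbits, and $\T=\add\{F^iT\mid i\in\Z\}$ is a cluster tilting subcategory. We then put
$$\Lambda_T=\bigoplus_{i\in\Z}\Hom(T,F^iT),$$
with the product $g\cdot f=F^i(g)\circ f$ for $f$ of degree $i$.
\end{defn}

By \eqref{finite}, the graded algebra $\Lambda_T$ is finite dimensional, and $F^iT_j\not\cong T_j$ for $i\neq0$. So the radical morphisms $T\to F^iT$ span an ideal with quotient $k^n$. These morphisms form a multiplicatively closed set of nilpotent elements, so this ideal is $\rad\Lambda_T$. The functor
$$H=\bigoplus_{i\in\Z}\Hom(T,F^i(-))$$
identifies $\T$ with the category of finitely generated graded projective $\Lambda_T$-modules, and $F$ with the shift of degree. Hence a morphism $y:P\to F^iP$ in $K^b(\T)$ is an endomorphism of the underlying ungraded complex. It has a trace $\tr(y)\in\Lambda_T/[\Lambda_T,\Lambda_T]$, and $\tr(Fy)=\tr(y)$.

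\begin{prop}\label{hasdual}
For every $F$-cluster tilting object $T$, the algebra $\Lambda_T$ has dual relations.
\end{prop}

\begin{proof}
Let $Q$ be the Gabriel quiver of $\Lambda_T$. Represent each arrow $a$ by a homogeneous element $T_{s(a)}\to F^{\deg a}T_{t(a)}$. This gives a graded surjection $kQ\to\Lambda_T$ whose kernel $I$ satisfies $\m^{N_0}\subset I\subset\m^2$ for some $N_0$. In this proof $\m$ is the arrow ideal of $kQ$.

Apply Lemma \ref{AR} to $X=T_j$. Sink maps and source maps in $\T$ are given by the arrows, so
$$E=\bigoplus_{t(a)=j}F^{-\deg a}\,T_{s(a)},\qquad E'=\bigoplus_{s(b)=j}F^{\deg b-1}\,T_{t(b)} .$$
Since $H(F^{-1}X[1])=0$, the map $H(E')\to H(Y)$ is surjective. Therefore
$$H(E')\longrightarrow H(E)\longrightarrow e_j\Lambda_T$$
is exact. From $e_j\m=\bigoplus_{t(a)=j}a\,kQ$ we get a graded isomorphism $H(E)\cong e_j\m/e_j\m I$. Under it, the kernel of the second map becomes $e_jI/e_j\m I$. So this right module is generated by the classes of elements $r_b\in e_jIe_{t(b)}$ of degree $1-\deg b$, one for each arrow $b$ starting at $j$.

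Summing over $j$ gives $I=\sum_b r_b\,kQ+\m I$. By iteration, $I=(r_b\mid b\in Q_1)+\m^N$ for every $N\geq N_0$. This is the assertion.
\end{proof}

We turn to the positivity of traces. It is enough to know one good $F$-cluster tilting object.

\begin{prop}\label{haspositive}
Suppose that $\D$ has an $F$-cluster tilting object $U$ such that
\begin{itemize}
\item[$(a)$] $\Hom(U,F^iU)=0$ for all $i<0$;
\item[$(b)$] the algebra $B=\End_{\D}(U)$ satisfies $\rad B\subset[B,B]$.
\end{itemize}
Then $\Lambda_T$ has positive traces for every $F$-cluster tilting object $T$.
\end{prop}

We fix $T$ and put $\U=\add\{F^iU\mid i\in\Z\}$. All presentations below are taken with respect to $\T$. The proof rests on two lemmas. The first is known in closely related settings, see \cite{BY}, and we include a direct argument.

\begin{lem}\label{functor}
There is a full $k$-linear functor $\Phi:\D\to K^b(\T)$ which sends each object to a presentation of it. Moreover $\Phi(F^iX)\cong F^i\Phi(X)$ for all $X$ and $i$.
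\end{lem}

\begin{proof}
Write $\D$ as the stable category of a Frobenius category $\E$, and let $\widetilde\T\subset\E$ be the preimage of $\T$. For $X\in\E$, add a projective object to a right $\T$-approximation of $X$ so as to make it a deflation. We obtain a conflation
$$T^1_X\xrightarrow{d_X} T^0_X\longrightarrow X,\qquad T^0_X,T^1_X\in\widetilde\T .$$
Since $\Ext^1_{\E}(\widetilde\T,\widetilde\T)=0$, a morphism $X\to Y$ lifts to a chain map $(f_1,f_0)$, which is unique up to homotopy. This defines a linear functor $\E\to K^b(\widetilde\T)\to K^b(\T)$. If $X$ is projective, its conflation splits and its image is zero. So the functor factors through $\D$, and we call the result $\Phi$.

Let $(f_1,f_0)$ be morphisms of $\E$ representing a chain map $\Phi(X)\to\Phi(Y)$. Then $f_0d_X-d_Yf_1$ factors through a projective-injective object $Z$. As $d_X$ is an inflation, this difference equals $hd_X$ for some $h$ factoring through $Z$. Now $(f_1,f_0-h)$ is a chain map in $\E$. It induces a morphism $X\to Y$ whose image under $\Phi$ is the given map. Thus $\Phi$ is full.

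The complex $F^i\Phi(X)$ is a presentation of $F^iX$. So the last assertion follows from Lemma \ref{pres}(1).
\end{proof}

\begin{lem}\label{difference}
There are presentations $P^0$ and $P^1$ of objects of $\U$ with the following property. For every $x:T\to F^iT$ there are morphisms $y^0:P^0\to F^iP^0$ and $y^1:P^1\to F^iP^1$ such that
$$x\equiv\tr(y^0)-\tr(y^1)\pmod{[\Lambda_T,\Lambda_T]}.$$
\end{lem}

\begin{proof}
Since $\U$ is cluster tilting, there is a triangle
$$T\xrightarrow{\ u\ } U^0\longrightarrow U^1\longrightarrow T[1],\qquad U^0,U^1\in\U .$$
Let $P^0=(T^1\xrightarrow{d}T^0)$ be a presentation of $U^0$, with approximation $p:T^0\to U^0$. Write $u=pg$ with $g:T\to T^0$. Apply the octahedral axiom to the factorization
$$d:\ T^1\longrightarrow T^1\oplus T\xrightarrow{(d,\,g)}T^0 .$$
It shows that the cone of $(d,g)$ is the cone of $pg=u$, namely $U^1$. So $P^1=(T^1\oplus T\to T^0)$ is a presentation of $U^1$. It is also the mapping cone of the chain map $g:T\to P^0$, and we have a triangle in $K^b(\T)$
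$$P^1[-1]\longrightarrow T\xrightarrow{\ g\ } P^0\longrightarrow P^1 .$$

We have $\Hom(U^1,F^iU^0[1])=0$. So Lemma \ref{pres}(2) shows that every morphism $P^1[-1]\to F^iP^0$ in $K^b(\T)$ is zero. Hence there is a chain map $y^0:P^0\to F^iP^0$ such that $y^0g$ is homotopic to $F^i(g)\,x$. A homotopy between them determines a chain map $y^1:P^1\to F^iP^1$ of mapping cones. This map is block triangular, with diagonal blocks $y^0$ and $x$, and $x$ sits in degree $-1$. Therefore $\tr(y^1)=\tr(y^0)-\tr(x)$. Finally $\tr(x)$ is the class of $x\in\Lambda_T$.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{haspositive}.}
Let $L\subset\Lambda_T/[\Lambda_T,\Lambda_T]$ be the span of the classes of the idempotents $e_1,\dots,e_n$. We claim that $\tr(y)\in L$ whenever $P$ is a presentation of an object of $\U$, $i\leq0$, and $y:P\to F^iP$.

In $K^b(\T)$, the complex $P$ is a direct sum of complexes $F^l\Phi(V)$, where $V$ is an indecomposable summand of $U$. The trace of $y$ is the sum of the traces of its diagonal blocks, and traces are unchanged by $F$. So we may suppose that $P=\Phi(V)$.

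If $i<0$, then $\Hom(V,F^iV)=0$ by $(a)$, and $y=0$ by Lemma \ref{functor}.

If $i=0$, then $y=\Phi(c\cdot1_V+f)$ with $c\in k$ and $f\in\rad\End(V)\subset\rad B$, again by Lemma \ref{functor}. The linear map $\tr\circ\,\Phi$ on $B$ vanishes on commutators. So $\tr\Phi(f)=0$ by $(b)$, and $\tr(y)=c\tr(1_P)\in L$. The claim follows.

Now let $x\in\rad\Lambda_T$ be homogeneous of degree $i\leq0$. By the claim and Lemma \ref{difference}, there are scalars $c_j$ with $x-\sum_jc_je_j\in[\Lambda_T,\Lambda_T]$. Passing to the commutative algebra $\Lambda_T/\rad\Lambda_T=k^n$, we see that all $c_j$ vanish. Thus $x\in[\Lambda_T,\Lambda_T]$. \qed

\bigskip

Propositions \ref{short}, \ref{hasdual} and \ref{haspositive} together give the main result of this section.

\begin{thm}\label{graded}
Suppose that $\D$ has an $F$-cluster tilting object satisfying conditions $(a)$ and $(b)$ of Proposition \ref{haspositive}. Then for every $F$-cluster tilting object $T$, the Gabriel quiver of $\Lambda_T$ has no loops and no $2$-cycles.
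\end{thm}

\section{Cluster structures of generalized cluster categories}

Throughout this section $A$ is a $\tau_2$-finite algebra of global dimension at most two, and $\D=D^b(A)$. This category is algebraic \cite{Hap}, and it satisfies \eqref{finite} by \eqref{orbit} and Theorem \ref{amiot}. To apply Theorem \ref{graded} we must lift cluster tilting objects from $\C_A$ to $\D$. The two lemmas needed are due to Amiot--Oppermann \cite{AO13a,AO14}. We give proofs for completeness.

\begin{lem}\label{lift}
Every rigid object $X$ of $\C_A$ is isomorphic to $\pi\widetilde X$ for some $\widetilde X\in\D$.
\end{lem}

\begin{proof}
The object $X$ is the cone of an element $d$ of $M=\Hom_{\C_A}(\pi U^1,\pi U^0)$, where $U^0=\bigoplus_pU^0_p$ and $U^1=\bigoplus_qU^1_q$ are sums of indecomposable projective $A$-modules. The connected algebraic group $G=\Aut(\pi U^0)\times\Aut(\pi U^1)$ acts on $M$. By Lemma \ref{pres}(2), the differential of the orbit map at $d$ is surjective. So the orbit $O$ of $d$ is open.

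The grading \eqref{orbit} gives compatible actions of $k^*$ on $G$ and $M$, hence an action of $G\rtimes k^*$ on $M$. This action preserves $O$, which is the only open $G$-orbit. So the stabilizer of $d$ maps onto $k^*$, and so does a maximal torus of the stabilizer. Hence $d$ is fixed by a one-parameter subgroup whose projection to $k^*$ is $z\mapsto z^N$ with $N>0$.

Let $S\subset G$ be the torus acting by scalars on each $U^0_p$ and $U^1_q$. Then $S\times k^*$ is a maximal torus of $G\rtimes k^*$. After replacing $d$ by another point of $O$, we may suppose that our one-parameter subgroup lies in $S\times k^*$. Say it acts by $z^{\alpha_p}$ on $U^0_p$ and by $z^{\beta_q}$ on $U^1_q$. Then every nonzero entry $d_{pq}$ is homogeneous of degree
$$(\beta_q-\alpha_p)/N=\lfloor\beta_q/N\rfloor-\lfloor\alpha_p/N\rfloor .$$
So $d$ is isomorphic to the image under $\pi$ of a morphism
$$\bigoplus_qF^{-\lfloor\beta_q/N\rfloor}U^1_q\longrightarrow\bigoplus_pF^{-\lfloor\alpha_p/N\rfloor}U^0_p$$
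of $\D$. We take $\widetilde X$ to be its cone.
\end{proof}

\begin{lem}\label{liftct}
If $T\in\D$ and $\pi T$ is a basic cluster tilting object of $\C_A$, then $T$ is $F$-cluster tilting, and $\Lambda_T=\End_{\C_A}(\pi T)$.
\end{lem}

\begin{proof}
As $\pi T$ is basic, the indecomposable summands of $T$ lie in different $F$-orbits. The subcategory $\T=\add\{F^iT\mid i\in\Z\}$ is functorially finite by \eqref{finite}, and $\Hom(\T,\T[1])=0$ by \eqref{orbit}. Suppose that $\Hom(\T,X[1])=0$ or $\Hom(X,\T[1])=0$. Then $\pi X\in\add\pi T$, so the identity of $\pi X$ factors through $\add \pi T$. Taking components of degree $0$ shows that $1_X$ factors through $\T$. Hence $X\in\T$. The last assertion is \eqref{orbit}.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{main}
Let $A$ be a $\tau_2$-finite algebra of global dimension at most two. Then the quiver of every basic cluster tilting object of $\C_A$ has no loops and no $2$-cycles. Consequently $\C_A$ has a cluster structure: $Q_{\mu_jT}=\mu_j(Q_T)$ for every basic cluster tilting object $T$ and every vertex $j$.
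\end{thm}

\begin{proof}
By Lemma \ref{liftct}, the object $U=A$ is $F$-cluster tilting. Since $A$ has global dimension at most two, the functor $F^{-1}=\nu[-2]$ preserves the class of complexes with cohomology in degrees at least $2$. This class contains $F^{-1}A=DA[-2]$. So $\Hom(A,F^iA)=H^0(F^iA)=0$ for $i<0$, which is condition $(a)$. Condition $(b)$ is Lemma \ref{lenzing}.

By Lemmas \ref{lift} and \ref{liftct}, the endomorphism algebra of any basic cluster tilting object of $\C_A$ is $\Lambda_T$ for an $F$-cluster tilting object $T$. The first assertion now follows from Theorem \ref{graded}. The second follows from the first by \cite[Theorem II.1.6]{BIRS}.
\end{proof}

\begin{rem}
The proof makes no use of mutation. We make no claim that all cluster tilting objects of $\C_A$ can be reached from $\pi A$.
\end{rem}

\begin{exm}
Let $A$ be given by the cycle $1\xrightarrow{a}2\xrightarrow{b}3\xrightarrow{c}1$ and the relation $ba=0$. It has global dimension two. The quiver $\widetilde Q_A$ has a second arrow $\rho:3\to1$, and $W_A=\rho ba$. Every path of length $4$ contains $ba$, so $A$ is $\tau_2$-finite. The cycle $acb$ is a nonzero element of degree $0$ in $\Lambda_A$. Thus nonzero oriented cycles need not have positive degree, and one has to work modulo commutators.
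\end{exm}

\begin{exm}
Let $A$ be given by arrows $1\xrightarrow{a}2\xrightarrow{b}3$ and $c:1\to3$, with the relation $ba=0$. It has global dimension two, and $c$ forms a $2$-cycle with the new arrow of $\widetilde Q_A$. So the conclusion fails, already for $\widetilde Q_A$, without $\tau_2$-finiteness.
\end{exm}

Theorem \ref{main} turns the recognition of acyclic cluster type into a question about quivers alone.

\begin{cor}
Let $A$ be a $\tau_2$-finite algebra of global dimension at most two, and let $Q$ be a finite acyclic quiver. The following are equivalent.
\begin{itemize}
\item[$1.$] $\widetilde Q_A$ is mutation equivalent to $Q$.
\item[$2.$] $\C_A$ is triangle equivalent to the cluster category $\C_{kQ}$.
\end{itemize}
If the underlying graph of $Q$ is a tree, they hold if and only if $A$ is derived equivalent to $kQ$.
\end{cor}

\begin{proof}
Assume 1. By Theorem \ref{main}, some cluster tilting object of $\C_A$ has quiver $Q$. By Keller--Reiten \cite{KR}, an algebraic $2$-Calabi--Yau category with such an object is equivalent to $\C_{kQ}$. Conversely, all cluster tilting objects of $\C_{kQ}$ are connected by mutations \cite{BMRRT}, so 2 implies 1. A derived equivalence induces an equivalence of cluster categories. For a tree $Q$, condition 2 implies that $A$ and $kQ$ are derived equivalent, by \cite{AO13b}.
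\end{proof}

The next corollary applies to all cluster tilting modules, not only to those obtained from the McKay quiver by mutation. For the latter see \cite{TV}.

\begin{cor}
Suppose that $k$ has characteristic zero. Let $G\subset SL_3(k)$ be a nontrivial finite cyclic group acting freely on $k^3\setminus\{0\}$, and let $R=k[x,y,z]^G$. Then the stable category of maximal Cohen--Macaulay $R$-modules has a cluster structure.
\end{cor}

\begin{proof}
Let $n=|G|$, and write a generator as $\mathrm{diag}(\zeta^{a_1},\zeta^{a_2},\zeta^{a_3})$, with $\zeta$ a primitive $n$-th root of unity and $0<a_j<n$. The $a_j$ are prime to $n$, and their sum is $n$ or $2n$. Inverting the generator if necessary, we may suppose that the sum is $n$. Under these conditions, Amiot--Iyama--Reiten \cite[Section 5]{AIR} prove that the stable category is equivalent to $\C_A$ for a $\tau_2$-finite algebra $A$ of global dimension at most two.
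\end{proof}

\section{Mutations of potentials with a cut}

We finish with the counterpart of Theorem \ref{main} for quivers with potential (QPs). Our terminology follows \cite{DWZ}, except that we allow loops to begin with. The Jacobian algebra $J(Q,W)$ is the quotient of $\widehat{kQ}$ by the closed ideal generated by the cyclic derivatives $\partial_bW$. The QP is Jacobi-finite if $J(Q,W)$ is finite dimensional, and reduced if $W\in\m^3$. A reduced QP is non-degenerate if neither $Q$ nor the quiver of any iterated mutation has a loop or a $2$-cycle.

\begin{defn}[\cite{HI}]
A cut of $(Q,W)$ is a set $C$ of arrows such that $W$ is homogeneous of degree $1$ when the arrows in $C$ have degree $1$ and the others have degree $0$. The truncated Jacobian algebra is the part $J(Q,W)_0$ of degree $0$. We call $C$ acyclic if the arrows outside $C$ form no oriented cycle.
\end{defn}

Call a reduced Jacobi-finite QP positive if its arrows can be given integer degrees such that $W$ is homogeneous of degree $1$ and $J(Q,W)$ has positive traces. In this case $J(Q,W)$ has the dual relations $r_b=\partial_bW$. So $Q$ has no loops and no $2$-cycles by Proposition \ref{short}, and we may mutate at any vertex.

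\begin{lem}\label{mutpos}
Every mutation of a positive QP is positive.
\end{lem}

\begin{proof}
Let $(Q',W')$ be the premutation of $(Q,W)$ at a vertex $j$. For arrows $a$ ending at $j$ and $b$ starting at $j$, put
$$\deg[ba]=\deg b+\deg a,\qquad \deg a^*=1-\deg a,\qquad \deg b^*=-\deg b,$$
as in \cite{AO14}. Then $W'$ is homogeneous of degree $1$. Write $J$ and $J'$ for the two Jacobian algebras, and $e=1-e_j$. We use three results of \cite[Section 6]{DWZ}.
\begin{itemize}
\item[$1.$] The algebra $J'$ is finite dimensional (Proposition 6.4 there).
\item[$2.$] Replacing each passage $ba$ through $j$ by $[ba]$ gives an isomorphism $eJe\cong eJ'e$ (Proposition 6.1 there).
\item[$3.$] For $\Lambda=J$ and $\Lambda=J'$, the inclusion $e\Lambda e\subset\Lambda$ induces an isomorphism
$$\rad(e\Lambda e)/[e\Lambda e,e\Lambda e]\cong\rad\Lambda/[\Lambda,\Lambda]$$
(see the proof of Proposition 6.9 there).
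\end{itemize}
The maps in 2 and 3 preserve degrees. So $J'$ has positive traces. By the graded splitting theorem \cite[Section 6]{AO14}, a right equivalence preserving degrees carries $(Q',W')$ to the direct sum of a reduced QP and a trivial QP, both homogeneous of degree $1$. The reduced summand is $\mu_j(Q,W)$, and its Jacobian algebra is isomorphic to $J'$ as a graded algebra. Hence it is positive.
\end{proof}

\begin{thm}\label{qp}
Let $(Q,W)$ be a reduced Jacobi-finite QP with a cut. Suppose that the cut is acyclic, or that the truncated Jacobian algebra has finite global dimension. Then $(Q,W)$ is non-degenerate. In particular, $(\widetilde Q_A,W_A)$ is non-degenerate for every $\tau_2$-finite algebra $A$ of global dimension at most two.
\end{thm}

\begin{proof}
The algebra $J=J(Q,W)$ vanishes in negative degrees. We claim that $\rad J_0\subset[J_0,J_0]$. If the cut is acyclic, then $\rad J_0$ is spanned by paths $p$ with $s(p)\neq t(p)$, and such a path equals $e_{t(p)}p-pe_{t(p)}$. In the other case the claim is Lemma \ref{lenzing}. So $(Q,W)$ is positive. By Lemma \ref{mutpos}, all its iterated mutations are positive, and their quivers have no loops and no $2$-cycles.

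The QP $(\widetilde Q_A,W_A)$ is reduced, and it is Jacobi-finite by Theorem \ref{amiot}. The arrows $\rho_r$ form a cut whose truncated Jacobian algebra is $A$. This proves the last assertion.
\end{proof}

By Example \ref{abac}, the existence of a cut alone does not suffice. Our last example shows that Theorem \ref{qp} does not follow from the non-degeneracy of rigid potentials, that is, of those with $\rad J=[J,J]$.

\begin{exm}
Let $A$ be a canonical algebra of type $(2,2,2,2)$. It has four parallel paths $p_1,\dots,p_4$ of length two, and
$$W_A=\rho_1(p_1+p_2+p_3)+\rho_2(p_1+\lambda p_2+p_4),\qquad\lambda\neq0,1 .$$
It is $\tau_2$-finite \cite{BKL}. Up to rotation, the cycles of degree $1$ are the eight cycles $\rho_ip_l$, so $W_A$ may be viewed as a $2\times4$ matrix. The relations imposed on these cycles by the Jacobian ideal are spanned by the matrices $XW_A$ and $W_AY$, where $X$ is a $2\times2$ matrix and $Y$ is a diagonal $4\times4$ matrix. Both families contain $W_A$, so together they span a space of dimension at most seven. Hence $\rad J/[J,J]$ is nonzero in degree $1$, and $W_A$ is not rigid.
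\end{exm}

\begin{thebibliography}{BMRRT}

\bibitem[Ami]{Ami} C.~Amiot, Cluster categories for algebras of global dimension 2 and quivers with potential, Ann. Inst. Fourier 59 (2009), 2525--2590.

\bibitem[AIR]{AIR} C.~Amiot, O.~Iyama and I.~Reiten, Stable categories of Cohen--Macaulay modules and cluster categories, Amer. J. Math. 137 (2015), 813--857.

\bibitem[AO1]{AO13a} C.~Amiot and S.~Oppermann, The image of the derived category in the cluster category, Int. Math. Res. Not. (2013), 733--760.

\bibitem[AO2]{AO13b} C.~Amiot and S.~Oppermann, Algebras of acyclic cluster type: tree type and type $\widetilde A$, Nagoya Math. J. 211 (2013), 1--50.

\bibitem[AO3]{AO14} C.~Amiot and S.~Oppermann, Cluster equivalence and graded derived equivalence, Doc. Math. 19 (2014), 1155--1206.

\bibitem[ART]{ART} C.~Amiot, I.~Reiten and G.~Todorov, The ubiquity of generalized cluster categories, Adv. Math. 226 (2011), 3813--3849.

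\bibitem[BKL]{BKL} M.~Barot, D.~Kussin and H.~Lenzing, The cluster category of a canonical algebra, Trans. Amer. Math. Soc. 362 (2010), 4313--4330.

\bibitem[BY]{BY} T.~Br\"ustle and D.~Yang, Ordered exchange graphs, in: Advances in Representation Theory of Algebras, Eur. Math. Soc., 2013, 135--193.

\bibitem[BIRS]{BIRS} A.~B.~Buan, O.~Iyama, I.~Reiten and J.~Scott, Cluster structures for 2-Calabi--Yau categories and unipotent groups, Compos. Math. 145 (2009), 1035--1079.

\bibitem[BMRRT]{BMRRT} A.~B.~Buan, R.~Marsh, M.~Reineke, I.~Reiten and G.~Todorov, Tilting theory and cluster combinatorics, Adv. Math. 204 (2006), 572--618.

\bibitem[BMR]{BMR} A.~B.~Buan, R.~Marsh and I.~Reiten, Cluster mutation via quiver representations, Comment. Math. Helv. 83 (2008), 143--177.

\bibitem[BIKR]{BIKR} I.~Burban, O.~Iyama, B.~Keller and I.~Reiten, Cluster tilting for one-dimensional hypersurface singularities, Adv. Math. 217 (2008), 2443--2484.

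\bibitem[CT]{CT} W.~Chang and Q.~Tang, Obstructions to Jacobi-finiteness of quivers with potentials, arXiv:2609.11200.

\bibitem[DK]{DK} R.~Dehy and B.~Keller, On the combinatorics of rigid objects in 2-Calabi--Yau categories, Int. Math. Res. Not. (2008), Art. ID rnn029.

\bibitem[DWZ]{DWZ} H.~Derksen, J.~Weyman and A.~Zelevinsky, Quivers with potentials and their representations I: Mutations, Selecta Math. 14 (2008), 59--119.

\bibitem[GLS]{GLS} C.~Geiss, B.~Leclerc and J.~Schr\"oer, Rigid modules over preprojective algebras, Invent. Math. 165 (2006), 589--632.

\bibitem[Hap]{Hap} D.~Happel, Triangulated Categories in the Representation Theory of Finite Dimensional Algebras, London Math. Soc. Lecture Note Ser. 119, 1988.

\bibitem[HI]{HI} M.~Herschend and O.~Iyama, Selfinjective quivers with potential and 2-representation-finite algebras, Compos. Math. 147 (2011), 1885--1920.

\bibitem[HZ]{HZ} Z.~Hua and G.~Zhou, Finite determinacy and rigidity of quiver potentials, arXiv:2610.35466.

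\bibitem[IY]{IY} O.~Iyama and Y.~Yoshino, Mutation in triangulated categories and rigid Cohen--Macaulay modules, Invent. Math. 172 (2008), 117--168.

\bibitem[Kel]{Kel} B.~Keller, Deformed Calabi--Yau completions, with an appendix by M.~Van den Bergh, J. Reine Angew. Math. 654 (2011), 125--180.

\bibitem[KR]{KR} B.~Keller and I.~Reiten, Acyclic Calabi--Yau categories, Compos. Math. 144 (2008), 1332--1348.

\bibitem[Len]{Len} H.~Lenzing, Nilpotente Elemente in Ringen von endlicher globaler Dimension, Math. Z. 108 (1969), 313--324.

\bibitem[Pal]{Pal} Y.~Palu, Cluster characters for 2-Calabi--Yau triangulated categories, Ann. Inst. Fourier 58 (2008), 2221--2248.

\bibitem[Pla]{Pla} P.-G.~Plamondon, Generic bases for cluster algebras from the cluster category, Int. Math. Res. Not. (2013), 2368--2420.

\bibitem[TV]{TV} L.~de Thanhoffer de V\"olcsey and M.~Van den Bergh, Some new examples of nondegenerate quiver potentials, Int. Math. Res. Not. (2013), 4672--4686.

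\end{thebibliography}

\end{document}
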